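\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{notn}[thm]{Notation}

\newcommand{\C}{\mathcal}
\newcommand{\F}{\mathfrak}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\eu}{\mathrm{eu}}

\title[$\HH$-strata of graded quantizations]{$\HH$-strata of arbitrary graded quantizations and the prime ideals of Sklyanin algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{16D60; 16S38; 17B63; 20G42}

\begin{document}

\begin{abstract}
We show that the torus-invariant prime ideals of a generic graded quantization are controlled by its semiclassical limit, with no assumption on its defining relations. If the limit has finitely many $\HH$-orbits of symplectic leaves, then the quantization has finitely many $\HH$-strata and satisfies the Dixmier--Moeglin equivalence. Under a first-order condition on these orbits, they are in order-preserving bijection with the $\HH$-strata. As an application, we prove the Dixmier--Moeglin equivalence for the generic Sklyanin algebra on $n\geq5$ generators, and we list all of its prime ideals when $n$ is odd.
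\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a noetherian algebra on which a torus $\HH$ acts rationally, and call an invariant prime ideal an \emph{$\HH$-prime}. When there are only finitely many $\HH$-primes, the stratification theory of Goodearl and Letzter~\cite{GL} carries out the first step of Dixmier's programme for $A$: it locates the primitive ideals and sorts them into finitely many $\HH$-orbits. The theory does not say when this finiteness holds, nor what the $\HH$-primes are.

For quantum matrices the answers are known in detail. Cauchon~\cite{Ca} classified the $\HH$-primes, Launois~\cite{La} found their inclusions, and Bell, Casteels and Launois~\cite{BCL} computed the dimension of each stratum by counting odd cycles in a permutation. These results match the geometry of the $\HH$-orbits of symplectic leaves in the space of ordinary matrices~\cite{BGY,GLL,Ya}, and the same is true for quantum groups~\cite{HL,Jo}. The match is established by computing both sides, the quantum one by means of iterated Ore extensions or the representations of $U_q(\F g)$. Brown and Goodearl~\cite[II.10]{BG} ask for general finiteness criteria, and Goodearl~\cite{Go} conjectures that the spectrum of a generic quantized coordinate ring always mirrors that of its semiclassical limit.

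Here we pass directly from the geometry to the algebra. A \emph{graded quantization} of an affine Poisson cone $X$ is the generic fibre $A$ of any flat, $\HH$-equivariant, graded deformation of $\CC[X]$ that induces the bracket (Definition~\ref{quantization}).

\begin{thm}\label{finite}
Let $A$ be a graded quantization of $X$. If $X$ has finitely many $\HH$-orbits of symplectic leaves, then $A$ has finitely many $\HH$-primes. Consequently $A$ satisfies the Dixmier--Moeglin equivalence and has finitely many $\HH$-orbits of primitive ideals.
\end{thm}

It is not enough to assume the Poisson Dixmier--Moeglin equivalence for $X$; see Example~\ref{downup}.

To identify the $\HH$-primes we use a condition on first derivatives. Roughly, an orbit of leaves is \emph{attractive} if some sum of a Hamiltonian vector field and an element of $\operatorname{Lie}\HH$ vanishes at a general point of the orbit and has positive weights in the normal directions (Definition~\ref{attractive}). Each graded ideal $J$ of $A$ has a flat limit $\bar J\subseteq\CC[X]$, with zero set $\VV(\bar J)$.

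\begin{thm}\label{bijection}
Suppose, in addition, that every $\HH$-orbit of symplectic leaves is attractive. Then $J\mapsto Y=\VV(\bar J)$ is an anti-isomorphism from the poset of $\HH$-primes of $A$ onto the poset of closures of these orbits. Every $\HH$-prime $J$ is completely prime, and the dimension of its stratum is at most the codimension of a general symplectic leaf in $Y$. If $Y$ is normal, then $\bar J$ is the prime ideal of $Y$.
\end{thm}

The closest earlier result is due to Losev, in the appendix to the paper~\cite{ES1} of Etingof and Schedler: a filtered quantization of a variety with finitely many symplectic leaves has finitely many prime ideals. It does not apply to algebras such as quantum matrices, whose brackets have degree zero and whose leaves move in continuous families. We borrow two ideas from that work. One is to restrict ideals to a formal slice, following Kaledin~\cite{Ka} and Losev~\cite{Lo}. The other is to bound traces by a holonomic $D$-module~\cite{ES1,ES2}. Theorem~\ref{finite} follows once the torus directions are made Hamiltonian. Theorem~\ref{bijection} needs a different argument, because a formal ideal at one point must be shown to be algebraic, and the boundary of an orbit may be a divisor. We show that any failure would produce a forbidden weight.

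The space of matrices satisfies our hypotheses (Example~\ref{matrices}). Since no presentation of $A$ is used, the theorems also reach algebras outside the scope of the usual methods. We apply them to the Sklyanin algebras $Q_n(E,\tau)$ of Odesskii and Feigin~\cite{OF}, the elliptic deformations of the polynomial ring in $n$ variables. Their ideals were studied in~\cite{ATV} for $n=3$ and in~\cite{LS,SS} for $n=4$; we know of no classification for larger $n$. Let $\Sigma_d\subseteq\CC^n$ be the cone over the variety swept out by the spans of $d$ points of the elliptic normal curve $E\subset\mathbb P^{n-1}$, with $\Sigma_0=\{0\}$.

\begin{thm}\label{sklyanin}
Let $E$ be a complex elliptic curve and let $n\geq5$. Put $r=\lfloor(n-1)/2\rfloor$ and $\gamma=\gcd(n,2)$. For all but countably many $\tau\in E$, the algebra $A=Q_n(E,\tau)$ has the following properties.
\begin{enumerate}
\item Its centre is a polynomial ring in $\gamma$ elements $C_i$ of degree $n/\gamma$.
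\item The primes containing all the $C_i$ form a chain $J_r\subset\dots\subset J_0$. They are primitive and completely prime, and $A/J_d$ has the Hilbert series of $\CC[\Sigma_d]$.
\item It satisfies the Dixmier--Moeglin equivalence, and only finitely many primes contain a given maximal ideal of the centre.
\item If $n$ is odd, the only other primes are $0$ and the maximal ideals $(C_1-\lambda)$, $\lambda\in\CC^*$.
\end{enumerate}
\end{thm}

Central elements of these degrees appear in the work of Odesskii and Feigin~\cite{OF,Od}; here they come out of the construction of $J_r$. All our results concern a transcendental deformation parameter.

\section{Preliminaries}

This section fixes the setting and recalls the stratification theory. We often use the fact that, in characteristic zero, a derivation of a noetherian ring that preserves an ideal also preserves the primes minimal over it.

\subsection{Graded Quantizations}
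Put $R=\CC[[t]]$ and let $\KK=\bigcup_e\CC((t^{1/e}))$, an algebraically closed field. Fix a torus $\HH$ with character lattice $\Lambda$ and Lie algebra $\F h=\operatorname{Hom}(\Lambda,\CC)$, and a homomorphism $\deg:\Lambda\to\mathbb Z$.

\begin{defn}\label{quantization}
Let $\C A$ be a $\Lambda$-graded $R$-algebra whose components $\C A_d$ of total degree $d$ are free of finite rank and vanish for $d<0$. Assume that $B=\C A/t\C A$ is commutative and finitely generated, and fix $0\neq\hbar\in tR$ with $[\C A,\C A]\subseteq\hbar\C A$. The operation $\{a,b\}=\hbar^{-1}[a,b]$ on $\C A$ induces a Poisson bracket on $B$. We call $A=\C A\otimes_R\KK$ a \emph{graded quantization} of $X=\operatorname{Spec}B$.
\end{defn}

Usually $\hbar=t$. The extra freedom lets us replace $R$ by $\CC[[t^{1/e}]]$ without changing $A$ or the Poisson algebra $B$. We call this \emph{enlarging $R$}.

The $\HH$-ideals of $A$ are its $\Lambda$-graded ideals. An ideal of an $R$-algebra is \emph{saturated} if the quotient has no $t$-torsion. If $I\subseteq A$ is a $\mathbb Z$-graded subspace, then $I_d$ is spanned by $I_d\cap\C A_d$ once $R$ is large enough, and we let $\bar I_d$ be the image of this intersection in $B_d$. Thus $\bar I=\bigoplus\bar I_d$ has the same Hilbert series as $I$.

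\begin{lem}\label{basic}
The rings $\C A$ and $A$ are noetherian, and $A$ is finitely generated. If $I$ is an $\HH$-ideal of $A$, then $\bar I$ is a Poisson $\HH$-ideal and $\operatorname{GKdim}A/I=\dim\VV(\bar I)$. If $I$ strictly contains an $\HH$-prime $J$, then $\dim\VV(\bar I)<\dim\VV(\bar J)$.
\end{lem}

\begin{proof}
It suffices to check the chain condition on $\mathbb Z$-graded one-sided ideals. For $\C A$, the $t$-adic filtration is complete in each degree and has associated graded ring $B[t]$. For $A$, the map $I\mapsto\bar I$ preserves strict inclusions. Lifts of homogeneous generators of $B$ generate $A$ by Nakayama's lemma. A saturated ideal of $\C A$ is preserved by $\{\C A,\cdot\}$, so $\bar I$ is Poisson. The dimension formula follows from the equality of Hilbert series. Finally, a proper factor of a prime noetherian algebra of finite GK dimension has smaller GK dimension.
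\end{proof}

In particular, after enlarging $R$, any finite set of $\HH$-ideals of $A$ comes from saturated graded ideals of $\C A$.

\subsection{$\HH$-Stratification Theory}
The \emph{stratum} of an $\HH$-prime $J$ consists of the primes whose largest $\HH$-ideal is $J$. A prime $P$ is \emph{rational} if the Goldie quotient ring of $A/P$ has centre $\KK$. Since $\KK$ is uncountable, $A$ satisfies the Nullstellensatz. Hence locally closed primes are primitive and primitive ideals are rational. The \emph{Dixmier--Moeglin equivalence} asserts that the three classes coincide.

\begin{thm}[{\cite{GL}, \cite[II.2, II.8]{BG}}]\label{strat}
Let $Z_J$ be the centre of the localization of $A/J$ at its regular homogeneous elements.
\begin{enumerate}
\item Localization and contraction identify the stratum of $J$ with $\operatorname{Spec}Z_J$. The ring $Z_J$ is a Laurent polynomial ring over its component of weight zero, which is a field. Its dimension is the rank of its group of weights.
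\item If $A$ has finitely many $\HH$-primes, then this field is $\KK$, the Dixmier--Moeglin equivalence holds, and the primitive ideals in each stratum form one $\HH$-orbit.
\end{enumerate}
\end{thm}

\subsection{Orbits of Symplectic Leaves}
Let $\F v$ be the Lie algebra of vector fields $h+\{f,\cdot\}$ on $X$, where $h\in\F h$ and $f\in B$. An irreducible closed subvariety $Y$ is \emph{stable} if $\F v$ preserves its prime ideal. A point $y\in Y$ is \emph{good} if $Y$ is smooth at $y$ and $\F v$ spans $T_yY$. The good points, if there are any, form a dense open subset of $Y$, which is one $\HH$-orbit of symplectic leaves.

Let $X_j$ be the closed set where $\F v$ spans a space of dimension at most $j$. We use the hypothesis of Theorem~\ref{finite} in the following algebraic form:
\begin{equation}\tag{F}
\dim X_j\leq j\quad\text{for all }j\geq0.
\end{equation}

\begin{lem}\label{leaves}
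Condition \textup{(F)} holds if and only if every stable subvariety has a good point. In that case there are finitely many stable subvarieties.
\end{lem}

\begin{proof}
A stable $Y$ lies in $X_{\dim Y}$. Under (F) it is therefore a component of $X_{\dim Y}$, and it does not lie in $X_{\dim Y-1}$. Conversely, $X_j$ is defined by the minors $\det(v_a(b_c))$ of size $j+1$, with $v_a\in\F v$ and $b_c\in B$. These generate a $\F v$-stable ideal, so the components of $X_j$ are stable. A component with a good point has dimension at most $j$.
\end{proof}

\begin{defn}\label{attractive}
Let $y$ be a good point of a stable subvariety $Y=\VV(\F p)$, and let $\F m_y\subset B$ be its maximal ideal. A pair $\theta=(h,f)\in\F h\times B$ is \emph{attracting at $y$} if $h+\{f,\cdot\}$ vanishes at $y$ and all its eigenvalues on $\F p/\F m_y\F p$ have positive real part. We call $Y$, or its dense orbit of leaves, \emph{attractive} if such pairs exist at a Zariski dense set of good points.
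\end{defn}

The condition on $\theta$ involves $f$ only through its differential at $y$.

\section{Slices and Traces}\label{slices}

In this section we attach a slice algebra to a good point $y$ of a stable subvariety $Y=\VV(\F p)$, and we bound the number of its invariant traces.

\begin{notn}
Choose $h_1,\dots,h_\rho\in\F h$ whose values form a basis of $T_yY$ modulo the Hamiltonian directions. Let $\C A'=\C A[\xi_1,\dots,\xi_\rho]$ be the Ore extension in which the $\xi_i$ commute and $\{\xi_i,a\}=h_i(a)$ for $a\in\C A$. Then $\C A'/t\C A'=B[\xi]$. By the choice of the $h_i$, the Poisson subvariety $Y'=Y\times\CC^\rho$ is symplectic at $y'=(y,0)$. Put $2s=\dim Y'$.

Let $\C C$ be the completion of $\C A'$ at the maximal ideal of $y'$, and let $\F m$ be the maximal ideal of $\C C$. The ideal of $y'$ contains $t$ and is polycentral, so it has the Artin--Rees property~\cite[4.2.7]{MR}. Completion is therefore exact on finitely generated modules. In particular, $\C C$ has no $t$-torsion and $\hat B=\C C/t\C C$ is the completion of $B[\xi]$ at $y'$.

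Let $\F h$ act trivially on the $\xi_i$. We write $\F d$ for the Lie algebra of derivations of $\C C$ spanned by $\F h$, the $\partial/\partial\xi_i$ and $\{\C C,\cdot\}$. Note that $[\F d,\F d]\subseteq\{\C C,\cdot\}$.
\end{notn}

The next lemma is a form of the quantum Darboux theorem used in~\cite{Lo}. We prove it because $\hbar$ need not generate $tR$.

\begin{lem}\label{darboux}
There are $p_1,q_1,\dots,p_s,q_s\in\F m$ with $\{p_i,q_j\}=\delta_{ij}$ and $\{p_i,p_j\}=\{q_i,q_j\}=0$, whose centralizer $S$ has the following properties.
\begin{enumerate}
\item Every element of $\C C$ is uniquely a series $\sum p^\alpha q^\beta c_{\alpha\beta}$ with $c_{\alpha\beta}\in S$.
\item A closed ideal of $\C C$ preserved by $\{\C C,\cdot\}$ equals $L[[p,q]]$, the set of series with coefficients in its intersection $L$ with $S$.
\item For each $\delta\in\F d$ there is $a\in\C C$ such that $\delta-\{a,\cdot\}$ kills all $p_i,q_i$. If $\delta(\F m)\subseteq\F m$, we may take $a\in\F m^2+t\C C$.
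\end{enumerate}
\end{lem}

\begin{proof}
If $s>0$, choose $p,q\in\F m$ with $\{p,q\}\equiv1$ modulo $\F m$, and put $\partial=\{\cdot,q\}$. For $c\in\F m^j$, the element
$$c'=\sum_{i=0}^j\frac{(-1)^i}{(i+1)!}\,p^{i+1}\partial^i(c)$$
lies in $\F m^{j+1}$ and satisfies $\partial c'\equiv c$ modulo $\F m^{j+1}$. Successive approximation gives $\partial(\F m)=\C C$, so we may change $p$ to arrange $\{p,q\}=1$.

Now $\pi(c)=\sum_i(-p)^i\partial^i(c)/i!$ is a continuous projection onto $\ker\partial$ that kills $p\C C$. Hence $c=\sum_ip^i\pi(\partial^ic)/i!$ is the unique expansion of $c$ in powers of $p$ over $\ker\partial$. Treat $\{p,\cdot\}$ and $q$ in the same way inside $\ker\partial$. This splits off one pair. Repeating the argument in its centralizer, with the filtration induced by the $\F m^j$, gives (1). The formula for the coefficients gives (2).

For (3), subtract from $\delta$ a derivation $\{a,\cdot\}$ with $\partial a=\delta q$. Then $\delta q=0$, and so $\delta p\in\ker\partial$. Subtract another with $a\in\ker\partial$ and $\{a,p\}=\delta p$. The result preserves the centralizer of $p,q$, and we continue there. We may drop the constant coefficient of the final element $a$. If the original $\delta$ preserves $\F m$, the coefficients of the $p_i$ and $q_i$ in $a$ lie in $\F m$, as required.
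\end{proof}

Write $\bar S=S/tS$, with maximal ideal $\F n$. Then $\hat B=\bar S[[p,q]]$. Since $\hat B/\F p\hat B$ is regular of dimension $2s$, part (2) gives
\begin{equation}\label{transverse}
\F p\hat B=\F n[[p,q]].
\end{equation}
Let $\F d_S$ consist of the elements of $\F d$ that kill all $p_i,q_i$. They act on $S$, they include $\{S,\cdot\}$, and $\F d=\F d_S+\{\C C,\cdot\}$.

Call an ideal of $\C A$ \emph{stable} if it is $\Lambda$-graded and preserved by $\{\C A,\cdot\}$. Call an ideal of $S$ \emph{stable} if it is closed and preserved by $\F d_S$. For stable $I\subseteq\C A$ and $L\subseteq S$, let $\hat I$ be the closure of $I\C A'$ in $\C C$. In Losev's notation, put
$$I_\dagger=\hat I\cap S,\qquad L^\dagger=\C A\cap L[[p,q]].$$
Both operations preserve stability and saturation. We have $\hat I=I_\dagger[[p,q]]$, so $I\subseteq L^\dagger$ if and only if $I_\dagger\subseteq L$. All of this commutes with enlarging $R$, provided that we keep the same $p_i,q_i$.

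A \emph{layer} is a $B$-module $N=I/I'$, where $tI\subseteq I'\subseteq I$ are stable ideals of $\C A$. Put $N_\dagger=I_\dagger/I'_\dagger$. The completion of $N[\xi]$ at $y'$ is $N_\dagger[[p,q]]$, whence
\begin{equation}\label{fibre}
N/\F m_yN\cong N_\dagger/\F nN_\dagger.
\end{equation}

\begin{prop}\label{traces}
Assume \textup{(F)}. The continuous linear forms on $\bar S$ that vanish on $\F d_S(\bar S)$ form a space of finite dimension $e(Y,y)$.
\end{prop}

\begin{proof}
Consider the $\hat B$-module of vector fields generated by $\F d$. It is generated by $\F v$ and the $\partial/\partial\xi_i$. The locus where it has rank at most $j+2s$ is thus the completion of $X_{j+2s-\rho}\times\CC^\rho$, which has dimension at most $j+2s$. The same module is generated by $\F d_S$, the $\partial/\partial p_i$ and the $\partial/\partial q_i$. So the locus in $\operatorname{Spec}\bar S$ where $\F d_S$ has rank at most $j$ has dimension at most $j$.

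We now argue as in~\cite{ES1,ES2}. Write $\bar S=\CC[[z_1,\dots,z_\nu]]/\F b$, and let $D$ be the ring of differential operators on $\CC[[z]]$. Let $M$ be the quotient of $D$ by the right ideal generated by $\F b$ and by lifts of the vector fields in $\F d_S$. The forms in question make up $\operatorname{Hom}_D(M,\Delta)$, where $\Delta$ is the continuous dual of $\CC[[z]]$. This is a simple right $D$-module with endomorphism ring $\CC$.

The characteristic variety of $M$ consists of covectors over $\operatorname{Spec}\bar S$ that annihilate $\F d_S$. Over the locus of rank $j$ these form a set of dimension at most $j+(\nu-j)$. Hence $M$ is holonomic, so it has finite length~\cite[Chapter 3]{Bj}, and the result follows.
\end{proof}

\section{The $\HH$-primes of a Quantization}

We now use the slices, first to count the $\HH$-primes and then to construct them.

\subsection{Proof of Theorem~\ref{finite}}
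Fix a stable subvariety $Y$. By Lemma~\ref{leaves}, we can choose a good point $y\in Y$ such that every stable subvariety through $y$ contains $Y$. Let $J_1,\dots,J_m$ be distinct $\HH$-primes for which $Y$ is a component of $\VV(\bar J_i)$ of maximal dimension. We show that $m\leq e(Y,y)$. In view of Lemma~\ref{leaves} and Theorem~\ref{strat}, this proves the theorem.

Enlarge $R$ so that each $J_i$ comes from a saturated ideal $\C J_i$ of $\C A$. Near $y$ we have $\VV(\bar J_i)=Y$. By~\eqref{transverse}, the image of $(\C J_i)_\dagger$ in $\bar S$ is therefore $\F n$-primary. As $S/(\C J_i)_\dagger$ is torsion-free and $t$-adically separated, it is free of finite positive rank over $R$. After enlarging $R$ again, with fraction field $K$, the algebra $K\otimes_RS/(\C J_i)_\dagger$ maps onto a matrix algebra over $K$. Let $L_i\subset S$ be the kernel of this representation, and let $\chi_i:S\to K$ be its character.

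The maximal ideals of a finite-dimensional algebra are minimal primes, so $L_i$ is stable. Derivations of a matrix algebra are inner, so $\chi_i$ vanishes on $\F d_S(S)$.

The saturated graded ideal $L_i^\dagger$ contains $\C J_i$ and lies in $\F m$. The zero set of its reduction contains $y$, and hence contains $Y$. Lemma~\ref{basic} now forces $L_i^\dagger=\C J_i$. Thus the $L_i$ are distinct, and the $\chi_i$ are linearly independent over $K$.

Consider the $R$-linear forms on the finite free module $S/\bigcap L_i$ that vanish on $\F d_S(S)$. They form a direct summand of the dual module, of rank at least $m$. Reducing a basis modulo $t$ gives at least $m$ independent forms of the kind counted in Proposition~\ref{traces}.\qed

\begin{ex}\label{downup}
The following algebra is of down-up type (compare~\cite{Jor}). Let $\sigma$ be the automorphism of $R[x,y,z]$ that scales the variables by $e^t$, $e^{\sqrt2t}$ and $1$, and put $a=z(x+y+z)$. Form $\C A$ by adjoining $u,d$ of degree one with
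$$uf=\sigma(f)u,\qquad fd=d\sigma(f),\qquad du=a,\qquad ud=\sigma(a).$$
The Casimir $z\in B$ has fibres of dimension three, so $B$ satisfies the Poisson Dixmier--Moeglin equivalence~\cite{BLLM}.

The prime $(z-1)$ of $A$ is rational, since $\KK(x,y)^\sigma=\KK$. Set $z=1$. For $j\geq1$, the lines $a=0$ and $\sigma^j(a)=0$ meet at a point $P_j$, and these points are distinct. Each gives a $j$-dimensional module with weights $f\mapsto\sigma^i(f)(P_j)$, $0\leq i<j$. If $f\in\KK[x,y]$ kills all finite-dimensional simple modules, then $a$ divides every $\sigma^i(f)$ with $i\geq0$, so $f=0$. The intersection of the annihilators of these modules is graded for $\deg u=1$, $\deg d=-1$ and vanishes in degree zero, so it is zero. Thus $(z-1)$ is not locally closed.
\end{ex}

\subsection{Attractive Subvarieties}
A pair $\theta=(h,f)$ acts on each layer $N$ by $h+\{\tilde f,\cdot\}$, where $\tilde f\in\C A$ lifts $f$. If its vector field vanishes at $y$, it also acts on the fibre $N/\F m_yN$.

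\begin{lem}\label{weights}
Let $\theta$ be attracting at a good point $y$ of $Y$, and let $S$ be the slice at $y$.
\begin{enumerate}
\item We have $S=R\oplus S_+$, where $S_+$ is a stable ideal containing every proper saturated stable ideal of $S$.
\item On the fibre at $y$ of any layer, the eigenvalue $0$ of $\theta$ has algebraic multiplicity at most one, and all other eigenvalues have positive real part.
\end{enumerate}
\end{lem}

\begin{proof}
Add to $h+\{\tilde f,\cdot\}$ a constant combination of the $\partial/\partial\xi_i$ so that it preserves $\F m$. Correct the result by Lemma~\ref{darboux}(3) to obtain $\delta\in\F d_S$. The $\partial/\partial\xi_i$ kill $\C A$, and brackets with elements of $\F m^2+t\C C$ act as zero on fibres. So~\eqref{fibre} carries the action of $\theta$ to that of $\delta$. Taking the layer $\F p\subset\C A/t\C A$ and using~\eqref{transverse}, we see that the eigenvalues of $\delta$ on $\F n/\F n^2$ have positive real part.

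Each finite-dimensional algebra $S/(S\cap\F m^j)$ is therefore generated by $t$ and by generalized eigenvectors of $\delta$ whose eigenvalues have positive real part. Its generalized $0$-eigenspace is the image of $R$, and the other generalized eigenspaces span an ideal. Passing to the limit gives $S=R\oplus S_+$, where $S_+=\delta(S)$ is a closed ideal. In the same way, every stable ideal $L$ satisfies
$$L=(L\cap R)\oplus(L\cap S_+).$$
Moreover, $\delta$ is bijective on $L\cap S_+$, and $\delta-\lambda$ is bijective on $L$ whenever $\lambda\neq0$ and $\operatorname{Re}\lambda\leq0$.

Apply this to $L=I_\dagger$, where $N=I/I'$. The fibre of $N$ is a quotient of $L$, so no such $\lambda$ is an eigenvalue. Its generalized $0$-eigenspace is a quotient of $(L\cap R)/t(L\cap R)$, which has dimension at most one. This proves (2).

If $L$ is proper and saturated, then $L\cap R=0$, so $L\subseteq S_+$. Finally, let $\delta'\in\F d_S$. Then $[\delta',\delta]=\{a,\cdot\}$ for some $a\in\C C$, and $a\in S$ because this derivation kills the $p_i,q_i$. Since $S/S_+$ is commutative and torsion-free, $\{a,S\}\subseteq S_+$. Hence $\delta'\delta(S)\subseteq\delta\delta'(S)+\{a,S\}\subseteq S_+$, and $S_+$ is stable.
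\end{proof}

The next theorem constructs the $\HH$-primes. It does not assume (F).

\begin{thm}\label{lift}
Suppose that $Y=\VV(\F p)$ is attractive, and that so is every stable subvariety of codimension one in $Y$. Then $A$ has a completely prime $\HH$-ideal $J=J(Y)$ with the following properties.
\begin{enumerate}
\item We have $\VV(\bar J)=Y$, and $\bar J=\F p$ if $Y$ is normal.
\item An $\HH$-ideal $I$ lies in $J$ if and only if $Y\subseteq\VV(\bar I)$.
\item Every weight of $Z_J$ is the weight of a nonzero homogeneous Casimir in $\CC(Y)$.
\end{enumerate}
\end{thm}

\begin{proof}
Take $y$, $\theta$ and $S_+$ as in Lemma~\ref{weights}, and put $\C W=\C C/S_+[[p,q]]$. This algebra is torsion-free and $t$-adically separated, and $\C W/t\C W=\hat{\C O}_{Y,y}[[\xi]]$ by~\eqref{transverse}. So $\C W$ is a domain. Let $\C J=S_+^\dagger$ be the kernel of $\C A\to\C W$, and put $J=\C J\otimes_R\KK$.

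The construction commutes with enlarging $R$, so $J$ is completely prime. If an $\HH$-ideal $I$ comes from a saturated ideal $\C I$ and $y\in\VV(\bar I)$, then $\C I_\dagger$ is proper. By Lemma~\ref{weights}(1), $\C I\subseteq\C J$. Thus (2) will follow from (1).

Let $\C J_k$ be the preimage of $t^k\C W$ in $\C A$. It is stable, and $\C J_1$ is the preimage of $\F p$. Division by $t^k$ embeds the layer $N_k=\C J_k/\C J_{k+1}$ in $\C W/t\C W$. The image is killed by the $\partial/\partial\xi_i$. We obtain finitely generated $\CC[Y]$-modules
$$\CC[Y]=N_0\subseteq N_1\subseteq N_2\subseteq\dots\subseteq\hat{\C O}_{Y,y},$$
on which each pair $(h,f)$ acts through its vector field on $Y$.

We first show that $N_k\subseteq\CC(Y)$. Since $y$ is good, some $v_i\in\F v$ form a local basis of the vector fields on $Y$. The vector field of $\theta$ is $\sum g_iv_i$, where the $g_i\in\C O_{Y,y}$ vanish at $y$. As the $v_i$ preserve $N_k$, the action of $\theta$ on $N_k/\F m_yN_k$ is zero. By Lemma~\ref{weights}(2), this fibre has dimension at most one. So $N_k$ has rank one, as required.

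Next we show that $N_k\subseteq\CC[\tilde Y]$, where $\tilde Y$ is the normalization of $Y$. Suppose instead that $N_k$ has a pole along a prime divisor $\tilde Z\subset\tilde Y$, of maximal order $a>0$. The image $Z=\VV(\F q)$ of $\tilde Z$ is a component of the support of $N_k/N_0$. It is therefore stable, and hence attractive. The fields in $\F v$ lift to $\tilde Y$ by Seidenberg's theorem~\cite{Se}, and they are tangent to $\tilde Z$.

Choose $z\in Z$ with an attracting pair $\theta'$, and $\tilde z\in\tilde Z$ above it. Taking $z$ general, we may assume the following at $\tilde z$: the varieties $\tilde Y$ and $\tilde Z$ are smooth; the map $\tilde Z\to Z$ is \'etale; and $N_k$ and $\F q$ generate the fractional ideals $(u^{-a})$ and $(u^b)$, where $u$ is a local equation of $\tilde Z$ and $b>0$. The vector field $v$ of $\theta'$ then vanishes at $\tilde z$. Let $\lambda$ be the value of $v(u)/u$ there. The fibres of $\F q$ and $N_k$ at $z$ map equivariantly onto those of $(u^b)$ and $(u^{-a})$ at $\tilde z$. They therefore have the eigenvalues $b\lambda$ and $-a\lambda$ respectively. The first has positive real part, so the second has negative real part. This contradicts Lemma~\ref{weights}(2), applied at $z$.

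Since $\CC[\tilde Y]$ is finite over $\CC[Y]$, there is $k_0$ with $N_k=N_{k_0}$ for all $k\geq k_0$. If $Y$ is normal, we may take $k_0=0$. For $k\geq k_0$ we have $\C J_{k+1}=t\C J_k+\C J_{k+2}$, and hence $\C J_{k_0+1}\subseteq t\C A+\C J_k$ for all $k$. Now $\bigcap_k\C J_k=\C J$, and each $\C A_d$ is finite over the complete ring $R$. By Chevalley's lemma, $\C J_k\cap\C A_d\subseteq t\C A+\C J$ for large $k$. It follows that
$$\C J_1^{\,k_0+1}\subseteq\C J_{k_0+1}\subseteq t\C A+\C J.$$
Thus $\F p^{k_0+1}\subseteq\bar J\subseteq\F p$, which proves (1).

For (3), enlarge $R$ and write a nonzero homogeneous element of $Z_J$ as $ab^{-1}$, with $a,b\in\C A/\C J$ homogeneous. Then $acb=bca$ for all $c\in\C A/\C J$, and so $a\{c,b\}=b\{c,a\}$. The leading coefficients of $a$ and $b$ in $\C W$ lie in $\CC(Y)$, have the same weights as $a$ and $b$, and satisfy the same identity. Their ratio is the required Casimir.
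\end{proof}

\subsection{Proof of Theorem~\ref{bijection}}
Theorem~\ref{lift} applies to every stable $Y$, and it shows that $J(Y)\subseteq J(Y')$ if and only if $Y'\subseteq Y$. Given an $\HH$-prime $J$, let $Y$ be a component of $\VV(\bar J)$ of maximal dimension. Then $J\subseteq J(Y)$, and equality holds by Lemma~\ref{basic}.

Finally, the weight of a homogeneous Casimir vanishes on those $h\in\F h$ that are tangent to the leaf at a general point of $Y$. The codimension of this subspace of $\F h$ is the codimension of the leaf in $Y$. The bound on the dimension of the stratum now follows from Theorems~\ref{strat}(1) and~\ref{lift}(3).\qed

\begin{ex}\label{matrices}
We check the hypotheses for $m\times n$ matrices. Let $G=SL_{m+n}$, with opposite Borel subgroups $B^\pm$, and give $G/B^+$ the Poisson structure $\sum_{\alpha>0}e_\alpha\wedge e_{-\alpha}$. The matrix Poisson space is a Schubert cell $X=B^+wB^+/B^+$. Its orbits of leaves are its transverse intersections with the cells $X^u=B^-uB^+/B^+$, for $u\leq w$; see~\cite{BGY,GY}.

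Fix a regular dominant weight $\lambda$, and let $\Delta_u$ be the extremal Pl\"ucker coordinate indexed by $u\lambda$. The Casimir tensor gives the identity of vector fields
$$\sum_{\alpha}\frac{e_\alpha\Delta_u}{\Delta_u}\,e_{-\alpha}=-h_u$$
for some $h_u\in\F h$, where the sum is over all roots. For $\alpha>0$ we have $e_\alpha\Delta_w=0$ on $X$ and $e_{-\alpha}\Delta_u=0$ on $X^u$. Hence the Hamiltonian field of $\log(\Delta_w/\Delta_u)$ on $X$ is $h_w+h_u+2v$, where
$$v=\sum_{\alpha>0}\frac{e_{-\alpha}\Delta_u}{\Delta_u}\,e_\alpha$$
vanishes on $X^u$. The characteristic polynomial of $v$ on the normal bundle of $X^u$ is torus-invariant, and so it is constant. At $uB^+$ its roots are the positive numbers $-(u\lambda,\alpha)$, for $\alpha>0$ with $u^{-1}\alpha<0$.

Every orbit is therefore attractive. Thus the $\HH$-primes of \emph{any} graded quantization of the matrix Poisson space form the Bruhat interval below $w$. For quantum matrices themselves the dimension bound is attained, both sides being the number of odd cycles of the toric permutation~\cite{BCL,Ya}.
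\end{ex}

\section{Prime Ideals of Sklyanin Algebras}

This last section deduces Theorem~\ref{sklyanin}. Here $\HH=\CC^*$ acts through the grading, and $\eu$ denotes the Euler vector field. Let $\C L$ be a line bundle of degree $n\geq5$ on $E$, and view $V=H^0(E,\C L)$ as a space of theta functions of order $n$. Put $B=\operatorname{Sym}V$, so that $X=V^*=\operatorname{Ext}^1(\C L,\C O_E)$. We write $\C E_\phi$ for the middle term of the extension $\phi\in X$.

We use the following known facts.

\begin{thm}\label{known}
\begin{enumerate}
\item \textup{(\cite{OF,TV})} The algebra $Q_n(E,\tau)$ is generated by $V$, with quadratic relations depending algebraically on $(E,\C L,\tau)$. Its Hilbert series is that of $Q_n(E,0)=B$.
\item \textup{(\cite{Od})} Identify $fg\in\operatorname{Sym}^2V$ with $f(x)g(y)+g(x)f(y)$, and let $\zeta$ be the logarithmic derivative of the odd theta function. Up to a nonzero scalar, the semiclassical bracket at $\tau=0$ is
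\begin{align*}
\{f,g\}(x,y)={}&n\zeta(x-y)\big(f(x)g(y)-g(x)f(y)\big)\\
&-f'(x)g(y)+g'(x)f(y)+f(x)g'(y)-g(x)f'(y).
\end{align*}
\item \textup{(\cite{FO,Po,HP,CKS})} The symplectic leaves of $\mathbb P(V^*)$ are the sets on which the isomorphism class of $\C E_\phi$ is constant. The leaf through $\phi$ has dimension $n-\dim\operatorname{End}\C E_\phi$.
\item \textup{(\cite{BH,Fi,ENP})} For $d\leq r$, the cone $\Sigma_d$ is normal of dimension $2d$. The prime ideal of $\Sigma_r$ is generated by a regular sequence of $\gamma$ forms $c_i$ of degree $n/\gamma$.
\end{enumerate}
\end{thm}

Taking $\tau=t\in E(R)$ gives an algebra $\C A$ whose components are free by (1). We thus have a graded quantization $A$ of $X$. Let $k_0\subset\CC$ be a countable algebraically closed field of definition of $(E,\C L)$. For each $\tau\in E(\CC)\setminus E(k_0)$ there is a $k_0$-isomorphism $\KK\cong\CC$ carrying the point $t$ to $\tau$, since both points are generic over $k_0$. It therefore suffices to prove Theorem~\ref{sklyanin} for $A$ over $\KK$.

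We recall what (3) says in terms of secants. The point $\phi$ lies in the span of an effective divisor $D$ exactly when $\C L(-D)\to\C L$ lifts to $\C E_\phi$. So for $1\leq d\leq r$ and $\phi\in\Sigma_d\setminus\Sigma_{d-1}$, we have $\C E_\phi\cong\C O(D)\oplus\C L(-D)$ with $\deg D=d$. The closure of the leaf through $\phi$ is the union of the spans of the divisors in $|D|$. Outside $\Sigma_r$ the bundle is semistable, and Atiyah's classification applies. If $n$ is odd, there is a single open leaf. If $n$ is even, these leaves have dimension $n-2$, apart from the four of dimension $n-4$ where $\C E_\phi\cong\C M\oplus\C M$.

\begin{lem}\label{secants}
The stable subvarieties of $\Sigma_r$ are $\Sigma_0,\dots,\Sigma_r$. Each is attractive and generically symplectic.
\end{lem}

\begin{proof}
Let $d\leq r$ and let $\phi(f)=\sum_{i=1}^de_if(u_i)$, where the $u_i$ are distinct in $E$ and the $e_i$ are nonzero. Since $2d<n$, the values and first derivatives of $f\in V$ at the $u_i$ may be prescribed freely. In particular, $(e,u)\mapsto\phi$ is an immersion. A quadratic form $F\in\operatorname{Sym}^2V$ has value $\frac12\sum e_ie_jF(u_i,u_j)$ at $\phi$, and its differential there is $\sum e_iF(u_i,\cdot)\in V$.

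By Theorem~\ref{known}(2), $\{f,g\}(x,x)=(n-2)(f'g-fg')(x)$, and the immersion is Poisson for the brackets
$$\{u_i,u_j\}=0,\qquad\{\log e_i,u_j\}=1-\tfrac n2\delta_{ij},\qquad\{\log e_i,\log e_j\}=n\zeta(u_i-u_j)\quad(i\neq j).$$
The middle matrix is invertible, since its eigenvalues are among $-n/2$ and $d-n/2$. So $\Sigma_d$ is stable, and the Hamiltonian fields span $2d$ dimensions at every such $\phi$.

A stable subvariety $Y$ of $\Sigma_d$ not contained in $\Sigma_{d-1}$ contains the spans of all divisors in some system $|D|$ of degree $d$. A general member of $|D|$ is reduced, so $Y$ contains a point $\phi$ as above. Hence $Y=\Sigma_d$.

Now take $\phi$ general and choose $g\in V$ with $g(u_i)=0$ and $e_ig'(u_i)=1$. Along $\Sigma_d$, the differential of $g$ at $\phi$ is $\sum du_i$. The brackets above show that
$$v=(n/2-d)\,\eu-\{g,\cdot\}$$
vanishes at $\phi$. The conormal space of $\Sigma_d$ at $\phi$ consists of those $f\in V$ that vanish doubly at each $u_i$. For such $f$ we have $e_i\{g,f\}(u_i,\cdot)=-f$. Thus $v$ acts on the conormal space by the scalar $(n/2-d)+d=n/2$, which is positive.
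\end{proof}

\begin{lem}\label{casimirs}
Every linear Poisson vector field on $X$ is a multiple of $\eu$. The equation of every stable hypersurface is a linear combination of the $c_i$, and the Casimirs of $B$ are the polynomials in the $c_i$.
\end{lem}

\begin{proof}
As $n\geq5$, the curve $E$ is the union of the zero-dimensional leaves of $\mathbb P(V^*)$. It is preserved by the flow of any linear Poisson vector field. Only finitely many projective transformations preserve $E$, and the first claim follows.

Let $F$ be the equation of a stable hypersurface. Then $\{F,\cdot\}=Fv$, where $v$ is a linear Poisson vector field with $v(F)=0$. Hence $v=0$, and $F$ is a Casimir. For odd $n$ the only stable hypersurface is $\Sigma_r$.

For even $n$, the stable hypersurfaces are the closures of the cones over the leaves of dimension $n-2$. There are infinitely many of them. Given one, let $\C M$ be a line subbundle of degree $n/2$ of the corresponding bundle. The pairing
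$$H^0(\C M)\times H^0(\C L\otimes\C M^{-1})\to\CC$$
defined by $\phi\in X$ is degenerate exactly when $\operatorname{Hom}(\C M,\C E_\phi)\neq0$. This happens on the given leaf but not for general $\phi$. Taking the determinant gives $\deg F\leq n/2$. Being a homogeneous Casimir, $F$ vanishes on the generically symplectic cone $\Sigma_r$. So $F$ lies in the span of $c_1,c_2$, and it follows that both are Casimirs.

Finally, each irreducible factor of a homogeneous Casimir defines a stable hypersurface.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sklyanin}]
By Lemma~\ref{secants}, Theorem~\ref{lift} gives completely prime graded ideals $J_d=J(\Sigma_d)$, and they form a chain. Since $\Sigma_d$ is normal, $\bar J_d$ is its prime ideal. Let $C_i\in J_r\cap\C A$ be homogeneous lifts of the $c_i$. Comparing Hilbert series shows that they generate $J_r$.

(1) Suppose that $C_i$ is not central, and let $t^j$ be the largest power of $t$ dividing $[C_i,\C A]$. Then $t^{-j}[C_i,\cdot]$ reduces to a nonzero Poisson derivation $\partial$ of $B$, with values in $\bar J_r$ and with $\partial c_i=0$. By degrees, $\partial=\sum_kc_kv_k$ for linear vector fields $v_k$. Since the $c_k$ are Casimirs, we have
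$$\sum_kc_k\big(v_k\{f,g\}-\{v_kf,g\}-\{f,v_kg\}\big)=0\qquad(f,g\in V).$$
The expressions in parentheses are quadratic, while the $c_k$ form a regular sequence of degree at least three. So each $v_k$ is Poisson. By Lemma~\ref{casimirs}, $\partial=c\cdot\eu$ for some $c\in B$. Now $\partial c_i=0$ gives $c=0$, a contradiction.

The $C_i$ are thus central, and they are algebraically independent because the $c_i$ are. The flat limit of the centre consists of Casimirs. Lemma~\ref{casimirs} and a comparison of Hilbert series show that the $C_i$ generate the centre.

(2) Let $J$ be a graded prime containing $J_r$. Then $\VV(\bar J)=\Sigma_d$ for some $d$, so $J=J_d$ by Theorem~\ref{lift}(2) and Lemma~\ref{basic}. The field $\CC(\Sigma_d)$ has no nonconstant Casimirs, so the stratum of $J_d$ is a single point by Theorem~\ref{lift}(3). Hence the $J_d$ are the only primes containing $J_r$. They are locally closed, and therefore primitive.

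(4) Let $n$ be odd. The only stable subvariety outside $\Sigma_r$ is $X$, which has good points and is trivially attractive. By Theorem~\ref{bijection}, the graded primes are $0$ and the $J_d$. The divisor of a homogeneous rational Casimir is supported on stable hypersurfaces, so its degree as a homogeneous function is a multiple of $n$. Theorems~\ref{strat} and~\ref{lift}(3) show that the stratum of $0$ is $\operatorname{Spec}\KK[C_1^{\pm1}]$. Thus exactly one prime contains $C_1-\lambda$ for each $\lambda\neq0$. The algebra $A/(C_1-\lambda)$ has associated graded ring $A/J_r$, which is a domain, so that prime is $(C_1-\lambda)$. This proves (4), and with Theorem~\ref{strat}(2) it gives (3) for odd $n$.

(3) Let $n$ be even, and let $F$ be a nonzero $\KK$-linear combination of $C_1,C_2$. After enlarging $R$ and rescaling, $F$ lies in $\C A$ and has nonzero reduction $\bar F$. Then $A/(F)$ is a graded quantization of $\operatorname{Spec}B/(\bar F)$. A stable subvariety of this hypersurface is either some $\Sigma_d$ or the closure of the cone over a single leaf. In both cases it has a good point. By Lemma~\ref{leaves} and Theorem~\ref{finite}, the algebra $A/(F)$ has finitely many graded primes and satisfies the Dixmier--Moeglin equivalence.

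A rational prime of $A$ contains a maximal ideal $(C_1-\lambda_1,C_2-\lambda_2)$ of the centre, and hence contains some such $F$. It is therefore locally closed, and the equivalence holds for $A$.

It remains to count the primes over this maximal ideal. If $\lambda_1=\lambda_2=0$, use (2). If $\lambda_i\neq0$, these primes lie in the strata of finitely many graded primes $J$ of $A/(F)$, with $C_i\notin J$. For each such $J$ we have $Z_J=\KK[z^{\pm1}]$, and $C_i$ is a nonzero scalar multiple of a nonzero power of $z$. Only finitely many primes of $Z_J$ contain $C_i-\lambda_i$.
\end{proof}

Our method needs a place of the ground field, of residue characteristic zero, at which the algebra becomes commutative. It therefore says nothing when both $E$ and $\tau$ are defined over a number field, and we close with a question.

Does Theorem~\ref{sklyanin} hold for every point $\tau\in E$ of infinite order?

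\end{document}
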